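# Positive Ricci curvature and infinite Betti numbers under optimal curvature decay

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a complete noncompact Riemannian manifold, and let $r$ be the distance from a base point $o$. Betti numbers are taken over $\mathbb Q$. Sha and Shen [SS] asked whether $\operatorname{Ric}\ge0$ together with
$$\sec\ge -C/(1+r^2)\tag{1}$$
forces finite topological type. The best previous results known to me are the following.

* The answer is yes in dimension three (Liu [L]) and under Euclidean volume growth [SS].
* If $\sec\ge-\lambda(r)$, with $\lambda\ge 0$ nonincreasing and $\int_0^\infty t\lambda(t)\,dt<\infty$, then the total Betti number is finite (Abresch [A]).
* Jiang and Yang gave counterexamples in dimensions $n\ge6$ [JY1] and then $n\ge5$ [JY2]. For each $2\le j\le n-2$, [JY2] gives an example with $\operatorname{Ric}>0$, (1) for some $C$, and $b_j=b_{n-j}=\infty$. It leaves dimension four open.
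* Four-manifolds with $\operatorname{Ric}\ge0$ and infinite topological type are known; see [AKL, M, J, WY]. Jiang's examples [J] have sectional curvature bounded below by a constant. I know of no four-dimensional example satisfying (1).

We settle dimension four and determine exactly which decay rates allow infinite Betti numbers.

**Theorem A.** *Let $n\ge4$, and let $\lambda:[0,\infty)\to(0,\infty)$ be nonincreasing with $\int_0^\infty t\lambda(t)\,dt=\infty$. There is a complete $n$-manifold with*
$$\operatorname{Ric}>0,\qquad \sec\ge-\lambda(r),\qquad b_2=b_{n-2}=\infty .$$

By the results of Liu and Abresch, both the dimension and the condition on $\lambda$ are optimal. One may take $C$ in (1) arbitrarily small, or take $\lambda(t)=1/((t+2)^2\log(t+2))$.

In the dimensions treated by Jiang and Yang, we can instead make the decay two-sided.

**Theorem B.** *For every $n\ge5$ there are a complete $n$-manifold and constants $c,C>0$ with*
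$$\operatorname{Ric}\ge\frac{c}{1+r^2},\qquad |\sec|\le\frac{C}{1+r^2},\qquad b_j=\infty\quad\text{for all }2\le j\le n-2 .$$

The same construction has a further consequence.

**Theorem C.** *For every $n\ge4$ there is a complete noncompact $n$-manifold with $\operatorname{Ric}\ge\varepsilon\,\mathrm{scal}\cdot g>0$ for some constant $\varepsilon>0$.*

Thus the higher-dimensional form of Hamilton's pinching conjecture, called the Hamilton–Ni conjecture in [DJ], is false. It holds in dimension three (Lee–Topping [LT], completing work of Lott and Deruelle–Schulze–Simon) and for Kähler manifolds (Deng–Ji [DJ]).

**Credit for methods.** The gluing and neck lemmas are variants of those of Perelman [P] and Colding–Naber [CN]. The disc bundles come from Cheeger's quotient construction [C]. Smoothing a cone angle by a profile like $x^{1-\varepsilon}$ appears in [P, M]. Iterating a symmetric block is in the spirit of [BNS, WY], and [WY] also uses Ricci flow to produce paths for necks. Inserting Eguchi–Hanson spaces into Ricci-positive orbifolds goes back to Anderson [An].

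## 2. Four tools

A *piece* is a compact connected Riemannian manifold $W$ with boundary $\partial_-W\sqcup\partial_+W$, where $\partial_-W$ may be empty. The unit normal $\nu$ points into $W$ along $\partial_-W$ and out of $W$ along $\partial_+W$. We put $\mathrm{II}(X,X)=\langle\nabla_X\nu,X\rangle$, so a Euclidean annulus has $\mathrm{II}>0$ at both ends.

We say that $W'$ *can be attached* to $W$ if $\partial_+W$ and $\partial_-W'$ are identified isometrically and $\mathrm{II}_{\partial_+W}\ge \mathrm{II}_{\partial_-W'}$.

For $g=dt^2+h(t)$, regard the curvature as a quadratic form $\mathcal R$ on $(\partial_t\wedge T\Sigma)\oplus\Lambda^2T\Sigma$, where $\Sigma$ is a slice. Its diagonal blocks are
$$-\tfrac12h''+\tfrac14h'h^{-1}h',\qquad \mathcal R^h-\tfrac14\Lambda^2h'.\tag{2}$$
Its off-diagonal block is, up to sign, the Codazzi term $\frac12d^{\nabla}h'$. In terms of the shape operator $S=\frac12h^{-1}h'$, the first block is $-S'-S^2$.

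**Lemma 1 (gluing).** *Suppose $W'$ can be attached to $W$. Suppose both have $\operatorname{Ric}>0$ and $\sec>k$, where $k$ is a continuous function on the union. Then the metric can be smoothed, keeping both inequalities, by an arbitrarily $C^0$-small change in an arbitrarily thin collar of the seam. The smoothing preserves common symmetries of the pieces.*

*Proof.* In Fermi coordinates $g=dt^2+h(t)$, where $h$ is continuous and $J=h'(0-)-h'(0+)\ge0$. Let $\omega$ be a smooth even probability density supported in $[-1,1]$ and nonincreasing in $|t|$. Put $\omega_\epsilon(t)=\epsilon^{-1}\omega(t/\epsilon)$ and $h_\epsilon=h*\omega_\epsilon$. Replace $h$ by $\chi h_\epsilon+(1-\chi)h$, where $\chi(t)$ is a fixed cutoff equal to $1$ near $0$. For $|t|\ge\epsilon$ the change is $O(\epsilon)$ in $C^2$.

For $|t|\le\epsilon$, put $s=\int_{-\infty}^t\omega_\epsilon$, and let the subscripts $\pm$ denote one-sided values at $0$. Up to errors that are $O(\epsilon)$ together with their tangential derivatives,
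$$h_\epsilon=h(0),\qquad h_\epsilon'=(1-s)h'_-+sh'_+,\qquad h_\epsilon''=(1-s)h''_-+sh''_+-\omega_\epsilon J .$$
By (2),
$$\mathcal R_\epsilon=(1-s)\mathcal R_-+s\mathcal R_++\Big[\tfrac12\omega_\epsilon J-\tfrac{s(1-s)}4Jh^{-1}J\Big]\oplus\Big[\tfrac{s(1-s)}4\Lambda^2J\Big]+O(\epsilon).$$
Since $s(1-s)\le\omega(t/\epsilon)=\epsilon\,\omega_\epsilon(t)$, both brackets are nonnegative for small $\epsilon$. The required inequalities are open, convex, and preserved by adding a nonnegative form. ∎

Because it acts coefficient by coefficient, this smoothing also preserves the warped form (3) below.

**Lemma 2 (necks).** *Let $h_s$, $0\le s\le1$, be a smooth path of metrics on $S^3$, and let $\kappa>0$. In each case below there is a piece $S^3\times I$ with $\partial_-$ isometric to $h_0$ and $\partial_+$ isometric to $a^2h_1$ for some $a>0$.*

*(a) If all $h_s$ have $\sec>0$, the piece can be chosen with $\sec>0$, with $\mathrm{II}<\kappa$ on $\partial_-$, and with $\mathrm{II}>0$ on $\partial_+$.*

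*(b) If all $h_s$ have $\sec>1$ and equal volumes, it can be chosen with $\operatorname{Ric}>0$, with $\mathrm{II}<1+\kappa$ on $\partial_-$, and with $\mathrm{II}>(1-\kappa)/a$ on $\partial_+$.*

*Both constructions are equivariant under any group preserving every $h_s$.*

*Proof.* (a) Take $L^2du^2+u\,h_{\eta\log u}$ on $1\le u\le e^{1/\eta}$, and put $t=Lu$. Then $S=(2t)^{-1}(I+\eta h^{-1}\dot h)$. The first curvature block is $t^{-2}(\frac14+O(\eta))$. The second is at least $u^{-1}(c_0-O(L^{-2}))$, where $c_0=\min_s\min\sec h_s>0$; here we use that every bivector in dimension three is decomposable. The off-diagonal block is $O(\eta\,t^{-1}u^{-1/2})$. Choose $\eta$ small and $L$ large.

(b) Following Moser, solve $\Delta_{h_s}u_s=-\frac12\operatorname{tr}_{h_s}\dot h_s$ and pull back by the flow of $\nabla u_s$. This equivariantly arranges $\operatorname{tr}_h\dot h=0$. Take
$$dt^2+t^{2-2\beta}h_{\eta\log t},\qquad\beta=\eta^{3/2},\qquad 1\le t\le e^{1/\eta}.$$
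Then $S=t^{-1}((1-\beta)I+\frac\eta2h^{-1}\dot h)$, and $t^\beta\to1$ uniformly as $\eta\to0$. For unit tangential $X$,
$$t^2\operatorname{Ric}(\partial_t,\partial_t)=3\beta(1-\beta)+O(\eta^2),\qquad t^2\operatorname{Ric}(\partial_t,X)=O(\eta),$$
$$t^2\operatorname{Ric}(X,X)\ge2(c_0-1)-o(1),$$
where now $c_0>1$. Since $\eta^2=o(\beta)$, the Ricci tensor is positive for small $\eta$. The boundary estimates follow from the formula for $S$. ∎

We also use Hamilton's theorem [H]: the normalized Ricci flow on a closed three-manifold preserves $\sec>0$ and converges smoothly to constant curvature. Hence any two positively curved metrics on $S^3$ are joined by a smooth path of such metrics, after pulling one back by a diffeomorphism.

**Lemma 3 (warping).** *Let $(W,g)$ be a piece with $\operatorname{Ric}>0$, and let $\Delta w<0$. For small $\gamma>0$ the metric*
$$g+e^{2\gamma w}|dz|^2\quad\text{on }W\times\mathbb R^k\tag{3}$$
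*has $\operatorname{Ric}>0$. Its principal curvatures along the boundary are those of $W$ together with $\gamma\partial_\nu w$.*

*Proof.* The Ricci tensor is block diagonal. It equals $\operatorname{Ric}_g-k\gamma\operatorname{Hess}w-k\gamma^2dw^2$ on $TW$, and $-\gamma\Delta w-k\gamma^2|\nabla w|^2$ on unit fibre vectors. ∎

If both boundary parts are nonempty, we obtain such functions by solving
$$\Delta w=-1,\qquad w|_{\partial_-W}=0,\qquad w|_{\partial_+W}=b.\tag{4}$$
The solution is affine in $b$, with a harmonic coefficient. By the Hopf lemma, $\partial_\nu w$ has the sign of $b$ on all of $\partial W$ when $|b|$ is large.

**Lemma 4 (rounding at a point).** *Suppose a four-dimensional metric satisfies $\mathrm{scal}>0$ and $\operatorname{Ric}>\varepsilon_0\,\mathrm{scal}\cdot g$, where $0\le\varepsilon_0<\frac14$. It can be changed in an arbitrarily small ball about a point $p$ so as to have constant curvature $1$ near $p$. The change preserves these inequalities and the isometries fixing $p$.*

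*Proof.* Let $g_1$ be the metric of curvature $1$ with the same normal coordinates $x$ at $p$, so that $g_1-g=O(|x|^2)$. Put $\chi=\chi_0(\log|x|/\log a)$, where the cutoff $\chi_0$ is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. As $a\to0$, we have $|x||\partial\chi|+|x|^2|\partial^2\chi|\to0$ uniformly. On $|x|\le a$, the Ricci tensor of $g+\chi(g_1-g)$ is therefore $(1-\chi)\operatorname{Ric}_g(p)+3\chi g(p)+o(1)$. The inequalities are open and convex. ∎

## 3. Paraboloids and disc bundles

Let $Y$ be the paraboloid $\{|w|^2=2z\}\subset\mathbb R^2\times\mathbb R$. Its metric is $dy^2+\varphi(y)^2d\vartheta^2$, with $\varphi$ concave and $\varphi'>0$. Its curvature is $(1+2z)^{-2}\ge(1+2y)^{-2}$.

Put $P=Y\times Y$, with radial coordinates $x,y$, and let $\rho=\sqrt{x^2+y^2}$. The eigenvalues of $\operatorname{Hess}(\rho^2/2)$ are $1$, $1$, $x\varphi'(x)/\varphi(x)$ and $y\varphi'(y)/\varphi(y)$. They all lie in $(0,1]$. So for $\rho\ge1$,
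$$\sec_P\ge0,\qquad \operatorname{Ric}_P\ge\frac1{9\rho^2},\qquad 0<\operatorname{Hess}\rho\le\frac1\rho\ \text{ on }(\nabla\rho)^\perp.\tag{5}$$
By the Gauss equation, the metric $h_*$ induced on $\{\rho=1\}\cong S^3$ has $\sec>0$.

Now let $\Sigma$ be a two-sphere with curvature $K>0$ and area $\mathcal A$, and put $F=2\pi/\mathcal A$. On the Hopf bundle $S^3\to\Sigma$, choose a connection form $\theta$ with $d\theta=F\,d\mathrm{area}$. Since $F$ is constant, the metric $k_b=g_\Sigma+b^2\theta^2$ has diagonal curvature operator, with eigenvalues
$$K-\tfrac34b^2F^2,\qquad \tfrac14b^2F^2,\qquad\tfrac14b^2F^2 .$$
Fix $\ell>0$ with
$$\tfrac34\ell^2F^2<\min K.\tag{6}$$
The quotient of $(S^3,k_\ell)\times Y$ by the antidiagonal circle action is the Hopf plane bundle over $\Sigma$, with metric
$$g_\Sigma+dy^2+B(y)^2\theta^2,\qquad B=\frac{\ell\varphi}{\sqrt{\ell^2+\varphi^2}}.\tag{7}$$

**Lemma 5.** *The metric (7) has $\sec\ge0$ and $\operatorname{Ric}>0$. The boundary of each disc bundle $\{y\le y_0\}$ has $\mathrm{II}\ge0$ and positive intrinsic curvature. There is a family $g_R$ of such metrics that converges to $P$, smoothly on compact subsets of $P$, as $R\to\infty$.*

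*Proof.* O'Neill's formula gives $\sec\ge0$. For $\operatorname{Ric}>0$, it suffices that each nonzero horizontal vector $X=(X_1,X_2)$ of $S^3\times Y$ lies in a positively curved horizontal plane. If $X_1\ne0$, pair $X$ with $(e,0)$, where $e\in\ker\theta$ is independent of $X_1$. If $X_2\neq0$, pair it with a horizontal vector whose $Y$-component is independent of $X_2$. Such a vector exists because the horizontal space projects onto $TY$.

The boundary statements follow from $B'>0$ and $B<\ell$.

For the last statement, take the ellipsoids $\Sigma_R=\{|w|^2=2z-z^2/R\}$, $R\ge1$, which converge smoothly to $Y$ on compact sets. Their semi-axes are $\sqrt R,\sqrt R,R$, so $K\ge R^{-2}$ and $\mathcal A\ge2\pi R^{3/2}$. Thus (6) holds with $\ell=R^{1/4}$.

Since $F\to0$, over each fixed disc of $Y$ we can trivialize the bundle so that $\theta=d\vartheta+A_R$ with $A_R\to0$ smoothly. The form $\varphi^2d\vartheta$ is smooth on the fibre, and
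$$B^2d\vartheta^2=\varphi^2d\vartheta^2-\frac{(\varphi^2d\vartheta)^2}{\ell^2+\varphi^2}.$$
As $\ell\to\infty$, the metrics (7) therefore converge smoothly to $g_Y+g_Y$. ∎

A boundary with $\mathrm{II}\ge0$ can be made strictly convex. Multiply the metric by $e^{2\eta\chi}$, where $\chi$ is supported near that boundary and satisfies $\chi=0$, $\partial_\nu\chi=1$ on it. For small $\eta>0$ this preserves strict curvature inequalities. We call this *convexifying*.

## 4. Proof of Theorem A

The idea is to use the permitted negative curvature to flatten a steep graph over $P$. Lemma 5 then adds topology at arbitrarily small cost.

**Proposition 6.** *Let $\mu>0$ be continuous and nonincreasing with $\int_0^\infty t\mu(t)\,dt=\infty$. Let $h$ be a positively curved metric on $S^3$, and let $\kappa>0$ and $D\ge0$. There is a piece $W$, diffeomorphic to the Hopf disc bundle minus an open ball, such that:*

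1. *$\operatorname{Ric}>0$ and $\sec>-\mu\big(D+d(\cdot,\partial_-W)\big)$;*
2. *$\partial_-W=(S^3,h)$, with $\mathrm{II}<\kappa$;*
3. *$\partial_+W$ is a positively curved $S^3$ with $\mathrm{II}>0$, and $d(\partial_-W,\partial_+W)>1$.*

*Proof.* **Step 1: a neck.** Hamilton's theorem and Lemma 2(a) give a positively curved cylinder $W_1$ satisfying item 2. Its other end is $a^2h_*$ and has $\mathrm{II}>\kappa_1$, for some $a,\kappa_1>0$. Fix $Q>0$ with $a\kappa_1\sqrt{1+Q^2}>1$, and put
$$C=D+\operatorname{diam}W_1+2a\sqrt{1+Q^2}.$$

**Step 2: flattening.** Let $q:[1,\infty)\to[0,Q]$ be smooth and nonincreasing, with $q(1)=Q$. On $\{\rho\ge1\}\subset P$ consider
$$g^q=g_P+q(\rho)^2d\rho^2 .$$
By (5) and the choice of $Q$, the metric $a^2g^q$ can be attached to $W_1$.

The metric $g^q$ is induced on the graph of $\int q\,d\rho$ in $P\times\mathbb R$. The second fundamental form of this graph is
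$$\frac{q\operatorname{Hess}\rho+q'd\rho^2}{\sqrt{1+q^2}}.$$
Its eigenvalues lie in $[-|q'|,1/\rho]$, so its determinant on any two-plane is at least $-|q'|/\rho$. The Gauss equation gives
$$\sec(g^q)\ge-|q'|/\rho.\tag{8}$$

Let $X$ be a unit tangent vector and $\mathbf n$ the unit normal of the graph, with projections $\bar X,\bar{\mathbf n}$ to $TP$. Since $\sec_P\ge0$,
$$R_P(\bar X,\bar{\mathbf n},\bar{\mathbf n},\bar X)\le|\bar{\mathbf n}|^2\operatorname{Ric}_P(\bar X,\bar X).$$
Both $1-|\bar{\mathbf n}|^2$ and $|\bar X|^2$ are at least $(1+Q^2)^{-1}$. Tracing the Gauss equation therefore gives
$$\operatorname{Ric}(g^q)\ge\frac1{9(1+Q^2)^2\rho^2}-\frac{3|q'|}\rho.\tag{9}$$

Put
$$m(\rho)=\min\{a^2\mu(C\rho),\,c\rho^{-2}\},\qquad c=\frac1{27(1+Q^2)^2}.$$
We claim that $\int_1^\infty\rho\, m(\rho)\,d\rho=\infty$. This is clear if the first term is the minimum for all large $\rho$. Otherwise $m(s)=cs^{-2}$ for arbitrarily large $s$. Since $m$ is nonincreasing, each such $s$ gives $\int_{s/2}^s\rho\, m\,d\rho\ge3c/8$, which proves the claim.

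We can thus choose $q$ with $|q'|<\rho\, m(\rho)$ and with $q=0$ for $\rho\ge\rho_1$, for some finite $\rho_1$. By (8) and (9), the metric $a^2g^q$ satisfies
$$\operatorname{Ric}>0,\qquad \sec>-\mu(C\rho).\tag{10}$$

**Step 3: adding topology.** By Lemma 5, we may regard $\{\rho\le\rho_1+2\}$ as a ball in the Hopf plane bundle on which $g_R\to g_P$ smoothly. On $\rho_1\le\rho\le\rho_1+1$, interpolate from $a^2g_P$ to $a^2g_R$ with a fixed cutoff. For large $R$, (10) persists on this compact annulus. Radial paths show that $D+d(\cdot,\partial_-W_1)\le C\rho$ on $\{1\le\rho\le\rho_1+1\}$. Hence item 1 holds there.

On the rest of the plane bundle use $a^2g_R$, which has $\sec\ge0$ and $\operatorname{Ric}>0$. Truncate at a large value $y=y_0$, convexify, and smooth the seam with $W_1$ by Lemma 1. The inequalities in item 1 are strict on a compact set, so they survive the arbitrarily small changes of distance. ∎

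**Dimension four.** Put $\mu(t)=\int_{2t}^{2t+1}\lambda$. It satisfies the hypotheses of Proposition 6, and $\mu(t)\le\lambda(2t)$.

Start with a strictly convex ball about $o$ in the round $S^4$. Attach pieces from Proposition 6 successively. At each stage, $h$ is the current boundary metric, $\kappa$ is a positive lower bound for its principal curvatures, and $D$ is the diameter of the part already built.

The resulting continuous metric $g_0$ is complete, by item 3. On each piece it has $\operatorname{Ric}>0$ and $\sec>-\mu(r_0)$, where $r_0=d_{g_0}(o,\cdot)$. Smooth the seams in disjoint collars to get a metric $g$ with these inequalities and with $g_0/4\le g\le4g_0$. Since $r\le2r_0$,
$$\sec>-\mu(r_0)\ge-\lambda(2r_0)\ge-\lambda(r).$$
All seams are three-spheres, and each attached piece has $H_2=\mathbb Z$. By Mayer–Vietoris, $b_2=\infty$.

**Dimensions $n\ge6$.** Multiply the four-dimensional example for $\lambda(\cdot+\pi)$ by the unit sphere $S^{n-4}$. The Künneth formula gives $b_2=b_{n-2}=\infty$.

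**Dimension five.** Start with $S^3\times\{y\le1\}\subset S^3\times Y$, convexified so slightly that $\sec>-\mu(r_0)$. Inductively, the current boundary is a product of a positively curved $(S^3,h)$ with a circle, and has $\mathrm{II}>\kappa>0$.

Take $W$ from Proposition 6, and take $w$ from (4) with $b\gg0$. Give $W\times S^1$ the metric (3), with the period of $z$ chosen to match the circle. As $\gamma\to0$, its curvature tends to that of the product. So for small $\gamma$ it satisfies item 1, it can be attached, and its outer boundary is again a strictly convex product of the same kind.

Iterate and smooth as before. Outside the initial piece, the manifold is the product of $S^1$ with a four-manifold having $b_2=\infty$. By Künneth and Mayer–Vietoris, $b_2=b_3=\infty$. ∎

## 5. A block that gains convexity

For Theorems B and C we need a single block whose local geometry can be repeated at all scales.

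Let $T=S^1\times S^1$ act on $\mathbb C^2$ in the standard way. Let $E$ be the blow-up of the closed unit ball at the origin. It is the Hopf disc bundle, and its zero section $Z$ contains the two $T$-fixed points $p=[1:0]$ and $p'=[0:1]$.

The diagonal circle rotates the fibres of $E$. If $\mathbb Z_N$ is its subgroup of order $N$, then $E_N=E/\mathbb Z_N$ is a smooth disc bundle, covered by the charts
$$(z_1^N,\ z_2/z_1)\ \text{ at }p,\qquad (z_2^N,\ z_1/z_2)\ \text{ at }p'.\tag{11}$$
The surjective homomorphism
$$\alpha:T\to T,\qquad\alpha(t_1,t_2)=(t_1^N,\ t_2/t_1)$$
has kernel $\mathbb Z_N$. We let $T$ act on $E_N$ by
$$\alpha(t)\cdot[x]=[t\cdot x].\tag{12}$$
In the chart at $p$ this is the standard action.

**Proposition 7.** *There are $\delta\in(0,1)$, a power of two $N\ge2$, and a $T$-invariant metric with $\operatorname{Ric}>0$ on $W=E_N\setminus(\text{open ball about }p)$, such that:*

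* *$\partial_+W=\partial E_N$ is the unit round $S^3/\mathbb Z_N$, with $\mathrm{II}>\delta$;*
* *$\partial_-W$ is a round sphere of some radius $r_-$, with the standard action and with $\mathrm{II}<\delta/(2r_-)$.*

*Proof.* **Step 1: a metric on $E$.** Use (7) with $\Sigma$ round of curvature $4$ and $\ell=1$, so that $k_1$ is the unit round metric. Truncate and convexify. Attach a neck from Lemma 2(a) along the Berger metrics $k_b$, ending at $k_1$. After smoothing and scaling, we have a $T$-invariant metric $g$ on $E$ with $\operatorname{Ric}>0$, unit round boundary, and $\mathrm{II}>\delta$ for some $\delta\in(0,1)$.

By Lemma 4, we may assume that $g$ has curvature $1$ near a small closed ball $\mathcal B$ of radius $\rho_0<\pi/2$ about $p$.

**Step 2: changing the angle along $Z$.** Let $f$ be the length of the Killing field generating the diagonal circle with period $2\pi$. Off $Z$, write $g=\bar g+f^2\omega^2$, where $\bar g$ is the quotient metric and $\omega$ is the connection form. Put $\Omega=d\omega$. For the unit vertical vector $e$ and horizontal $X$, the standard circle-bundle formulas read
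$$\begin{aligned}
\operatorname{Ric}(e,e)&=-f^{-1}\Delta f+\tfrac14f^2\Omega_{ij}\Omega^{ij},\\
\operatorname{Ric}(e,X)&=-\tfrac12\big(f\operatorname{div}\Omega+3\,\iota_{\nabla f}\Omega\big)(X),\\
\operatorname{Ric}(X,X)&=\operatorname{Ric}_{\bar g}(X,X)-f^{-1}\operatorname{Hess}f(X,X)-\tfrac12f^2|\iota_X\Omega|^2,
\end{aligned}\tag{13}$$
with all derivatives taken in $\bar g$.

In normal polar coordinates $(y,\vartheta)$ along $Z$, we have $\bar g=dy^2+\bar g_y$ and $\omega=d\vartheta+A_y$. Smoothness and circle invariance imply that $\bar g_y$, $A_y$ and $f/y$ are smooth and even in $y$, with $f/y=1$ at $y=0$. Consequently,
$$\Omega,\quad\operatorname{div}\Omega,\quad f^{-1}\operatorname{Hess}f,\quad f^{-1}\iota_{\nabla f}\Omega\qquad\text{are bounded.}\tag{14}$$

Choose an invariant cutoff $\chi$ that vanishes near $\partial E$ and equals $1$ outside a closed collar of $\partial E$ disjoint from $Z\cup\mathcal B$. For $\varepsilon,\sigma\in(0,1)$, put
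$$\tilde g=\bar g+\tilde f^2\omega^2,\qquad\tilde f=f\,(\sigma^2+f^2)^{-\varepsilon\chi/2}.$$
On the collar, $\tilde f\to f$ in $C^2$ as $\varepsilon\to0$, uniformly in $\sigma$. Elsewhere $\tilde f=\Phi(f)$, where $\Phi(s)=s(\sigma^2+s^2)^{-\varepsilon/2}$ satisfies
$$1-\varepsilon\le\frac{s\Phi'}{\Phi}\le1,\qquad \Phi''=-\frac{\varepsilon s\,(3\sigma^2+(1-\varepsilon)s^2)}{(\sigma^2+s^2)^{2+\varepsilon/2}}\le0.\tag{15}$$
Also $s(1+s^2)^{-\varepsilon/2}\le\Phi(s)\le s^{1-\varepsilon}$. So both $\Phi(f)$ and $f\Phi'(f)$ tend to $f$ as $\varepsilon\to0$, uniformly on $E$ and in $\sigma$. Finally,
$$-\frac{\operatorname{Hess}\tilde f}{\tilde f}=-\frac{f\Phi'}{\Phi}\,\frac{\operatorname{Hess}f}{f}-\frac{\Phi''}{\Phi}\,df^2,\qquad \iota_{\nabla\tilde f}\Omega=(f\Phi')\,\frac{\iota_{\nabla f}\Omega}{f}.$$
By (13)–(15), in corresponding orthonormal frames,
$$\operatorname{Ric}_{\tilde g}\ge\operatorname{Ric}_g-o(1)\qquad\text{as }\varepsilon\to0,\ \text{uniformly in }\sigma.$$
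Fix $\varepsilon$ so small that $\operatorname{Ric}_{\tilde g}$ has a positive lower bound for all $\sigma$, and that $1-\varepsilon>\cos^2\rho_0$.

For any $N\ge2$, now take $\sigma=N^{-1/\varepsilon}$. With the angle $\hat\vartheta=N\vartheta$, the metric near $Z$ is
$$\bar g+(\tilde f/N)^2(d\hat\vartheta+NA_y)^2.$$
Here $\tilde f/(Ny)$ is smooth, even in $y$, and equal to $1$ at $y=0$. So $\tilde g$ descends to a smooth metric on $E_N$ with $\operatorname{Ric}>0$. Its boundary has $\mathrm{II}>\delta$, **with $\delta$ independent of $N$**.

**Step 3: the inner boundary.** On $\mathcal B$, with $\rho$ now the distance from $p$,
$$g=d\rho^2+\sin^2\!\rho\,\big(d\psi^2+\sin^2\!\psi\,d\vartheta_1^2+\cos^2\!\psi\,d\vartheta_2^2\big),\qquad f=\sin\rho\sin\psi .$$
Remove the interior of $\mathcal B/\mathbb Z_N$ from $E_N$. By (15), the new boundary has $\mathrm{II}\le\cot\rho_0$. Its metric is $\sin^2\!\rho_0\,h_{\tau_1}$, where $\tau_1=\sigma^{-1}\sin\rho_0$ and
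$$h_\tau=d\psi^2+\Psi_\tau(\sin\psi)^2d\hat\vartheta_1^2+\cos^2\!\psi\,d\vartheta_2^2,\qquad\Psi_\tau(s)=s(1+\tau^2s^2)^{-\varepsilon/2}.$$
These are smooth $T$-invariant metrics on $S^3$, and $h_0$ is the unit round metric. With $s=\sin\psi$, the curvature operator of $h_\tau$ has eigenvalues
$$1,\qquad\frac{s\Psi_\tau'}{\Psi_\tau},\qquad\frac{s\Psi_\tau'}{\Psi_\tau}-\cos^2\!\psi\,\frac{\Psi_\tau''}{\Psi_\tau}.$$
As in (15), all are at least $1-\varepsilon$. The volume $v(\tau)$ of $h_\tau$ decreases to $0$ as $\tau\to\infty$.

Fix $c$ with $\cos\rho_0<c<\sqrt{1-\varepsilon}$, and fix $\kappa\in(0,1)$ with $(1-\kappa)c>\cos\rho_0$. The metrics
$$c^2\big(v(\tau_1)/v(\tau)\big)^{2/3}h_\tau,\qquad0\le\tau\le\tau_1,$$
have equal volumes and $\sec>1$. Apply Lemma 2(b), and scale the neck so that its outer end is $\sin^2\!\rho_0\,h_{\tau_1}$. There $\mathrm{II}>(1-\kappa)c/\sin\rho_0>\cot\rho_0$, so the punctured $E_N$ can be attached to it.

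The inner end of the neck is round, of some radius $r_-$, and satisfies
$$r_-\,\mathrm{II}<2c\big(v(\tau_1)/v(0)\big)^{1/3}.$$
As $N\to\infty$ we have $\tau_1\to\infty$, so the right side tends to $0$. Choose a large power of two $N$, and smooth the seam by Lemma 1. ∎

## 6. Proof of Theorem B

**Step 1: extending the block.** On $W$, solve (4) with $b\ll0$. The solution $w$ is $T$-invariant and has $\partial_\nu w<0$ on $\partial W$. Attach to $W$ the positively curved cylinder
$$[0,L]\times S^3/\mathbb Z_N,\qquad dt^2+u(t)^2g_{S^3},\qquad u=1+\delta t-\frac{\delta t^2}{4L}.$$
Call the union $V$. Extend $w$ continuously over the cylinder by $w'=-(b_1+t)u^{-3}$, where $b_1>\max_{\partial_+W}|\partial_\nu w|$. Then $\Delta w=-u^{-3}<0$ on the cylinder, and $\partial_\nu w$ drops across the seam.

As $L\to\infty$, we have $u(L)=1+\frac34\delta L\to\infty$ and $u(L)w'(L)\to0$. Fix $L$ so large that
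$$\Lambda:=u(L)/r_->1,\qquad w'(L)>\Lambda^{-1}\max_{\partial_-W}\partial_\nu w.\tag{16}$$
On $\partial_+V$ we have $\mathrm{II}=\delta/(2\Lambda r_-)$, and $w$ equals a negative constant $-w_0$.

**Step 2: a locally self-similar orbifold.** Let $\Gamma_j=\ker\alpha^j$. Then $\Gamma_0$ is trivial, and for $j\ge1$,
$$\Gamma_j=\{(\zeta,\zeta^{m_j}):\zeta^{N^j}=1\},\qquad m_j=1+N+\dots+N^{j-1}.$$
In the two charts (11), this element acts with weights
$$(\zeta,\zeta^{m_j})\qquad\text{and}\qquad(\zeta^{1+Nm_j},\zeta^{-m_j})=(\zeta^{m_j},\zeta^{-m_j}).\tag{17}$$
Since $m_j$ is odd and $N$ is a power of two, $\Gamma_j$ acts freely on $V\setminus\{p'\}$.

Let $V_j$ be $V/\Gamma_j$ with lengths multiplied by $\Lambda^j$, and give it the function $w-jw_0$. By (12), $\partial_+V_j$ is the quotient of the round sphere of radius $\Lambda^{j+1}r_-$ by $\alpha^{-1}(\Gamma_j)=\Gamma_{j+1}$. So is $\partial_-V_{j+1}$. By Proposition 7 and (16), both $\mathrm{II}$ and $\partial_\nu w$ drop across this seam.

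Fill $\partial_-V_0$ with a spherical cap having $\mathrm{II}=\delta/(2r_-)$. On the cap, let $w$ vanish on the boundary and have constant negative Laplacian, so small that $\partial_\nu w$ drops here too. We obtain an orbifold
$$X=\mathrm{cap}\cup V_0\cup V_1\cup\cdots$$
with a continuous function $w$. Its singular points are the images $p_j'\in V_j$ of $p'$, for $j\ge1$.

Put $k=n-4$, and consider $G=g_X+e^{2\gamma w}|dz|^2$ on $X\times\mathbb R^k$. Over $V_j$, the substitution
$$z'=s_jz,\qquad s_j=\Lambda^{-j}e^{-\gamma jw_0}\le1,\tag{18}$$
identifies $\Lambda^{-2j}G$ locally with the metric over $V_0$. By Lemma 3, one small $\gamma$ gives $\operatorname{Ric}>0$ over every piece. All seams satisfy the attaching condition.

Up to scaling, (18), and passage to finite covers, there are only three seams: the one at the cap, the one inside $V$, and the one between consecutive blocks. Smooth each model once, $T$-equivariantly, by Lemma 1. (For this purpose $\mathbb R^k$ may be replaced by a torus.) Use the same smoothing at every occurrence. The metric keeps its warped form, and compactness of the models gives
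$$\operatorname{Ric}_G\ge c\Lambda^{-2j},\qquad|\sec_G|\le C\Lambda^{-2j}\qquad\text{over }V_j,\tag{19}$$
with $c,C>0$ independent of $j$. The construction also works for $k=0$, when it gives (19) on $X$ itself.

**Step 3: a circle bundle with smooth total space.** Two invariant discs in $V$ meet only at $p'$. The first, $D^-$, is the remaining part of $Z$, continued through the neck. It ends on the circle $\{z_1=0\}$ of $\partial_-V=S^3$. The second, $D^+$, is the fibre through $p'$, continued through the cylinder. It ends on the image of $\{z_1=0\}$ in $\partial_+V=S^3/\mathbb Z_N$.

Hence the images of $D^+$ in $V_j$ and of $D^-$ in $V_{j+1}$ form an orbifold two-sphere $C_j$ through $p'_j$ and $p'_{j+1}$. The spheres $C_0,C_2,C_4,\dots$ are disjoint and contain all singular points of $X$.

The $T$-action on $V_0$ extends over $V_1$ by the rule (12). Away from its two ends, $V_j\cup V_{j+1}$ is $(V_0\cup V_1)/\Gamma_j$ scaled by $\Lambda^j$.

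Pull the oriented normal bundle of $C_0$ back to an invariant tubular neighbourhood. The tautological section trivializes this pullback off $C_0$. So it extends to a $T$-equivariant Hermitian line orbibundle on $V_0\cup V_1$, trivial outside the tube. Choose an invariant unitary connection that is trivial outside the tube. Divide these data by $\Gamma_j$ for each even $j$, and extend trivially over the cap. This gives a line orbibundle on $X$. Let $M^5$ be its unit circle bundle and $\Theta$ its connection form.

At each singular point, the local group acts on the fibre by one of the two weights $\zeta^{\pm m_j}$ in (17). This action on the circle is free, so **$M^5$ is a smooth manifold**.

On $M^n=M^5\times (S^1)^{k-1}$ take the metric
$$g_X+e^{2\gamma w}\big(\eta^2\Theta^2+dz_2^2+\dots+dz_k^2\big).$$
Locally $\eta\Theta=dz_1+\eta A$. After the rescaling (18), the metric is obtained from the model for $G$ by replacing $dz_1'$ with $dz_1'+\eta s_jA$. The forms $A$ can be taken from a fixed finite list, in fixed orbifold charts, because all the connections come from $V_0\cup V_1$. The change is therefore $O(\eta)$ in $C^2$, uniformly in $j$. For small $\eta>0$, (19) persists with new constants.

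The fibres have bounded diameter, since $w$ is bounded above. The diameter of $V_j$ and the distance between its two ends are both comparable to $\Lambda^j$. Thus $M^n$ is complete, and $1+r$ is comparable to $\Lambda^j$ over $V_j$. This proves the curvature bounds.

**Step 4: Betti numbers.** Since $T$ is connected, $\Gamma_j$ acts trivially on the homology of $V$. Hence $H_2(V_j;\mathbb Q)=\mathbb Q$. The seams are rational homology spheres, so $b_2(X)=\infty$. Also $H^4(X;\mathbb Q)=0$, because $X$ is a connected noncompact four-orbifold.

The rational Gysin sequence of $M^5\to X$ contains the exact segments
$$H^0(X)\to H^2(X)\to H^2(M^5),\qquad H^3(M^5)\to H^2(X)\to H^4(X).$$
So $b_2(M^5)=b_3(M^5)=\infty$. The Künneth formula gives $b_j(M^n)=\infty$ for all $2\le j\le n-2$. ∎

## 7. Proof of Theorem C

For $n\ge5$ this follows from Theorem B. For $n=4$, take the orbifold $X$ of Section 6 with $k=0$. By (19),
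$$\operatorname{Ric}>\varepsilon_0\,\mathrm{scal}\cdot g>0\tag{20}$$
for some $\varepsilon_0\in(0,\frac17)$. By (17), each local group has the form
$$G_d=\{\operatorname{diag}(\zeta,\zeta^{-1}):\zeta^d=1\},$$
with $d\ge2$ a power of two. We show how to replace such a point by two points with group $G_{d/2}$, inside an arbitrarily small ball, while keeping (20) with the same $\varepsilon_0$.

By Lemma 4, applied in an orbifold chart, we may assume that the curvature is $1$ near the point. The Ricci-flat Eguchi–Hanson metric on the resolution of $\mathbb C^2/\{\pm1\}$ is
$$\frac{ds^2}{1-s^{-4}}+s^2(\sigma_1^2+\sigma_2^2)+s^2(1-s^{-4})\sigma_3^2,\qquad s\ge1.$$
Here the $\sigma_i$ are orthonormal for the unit sphere, and $\sigma_3$ is dual to the Hopf direction. Direct differentiation shows that $\operatorname{Hess}(s^2)$ has eigenvalues $2(1\pm s^{-4})$, each twice. In particular $\Delta(s^2)=8$.

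Replace $s^{-4}$ by $\chi(s/R)s^{-4}$, where the cutoff $\chi$ is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The resulting metric $g'$ has $\operatorname{Ric}=O(R^{-6})$, and the eigenvalues of $\operatorname{Hess}(s^2)$ change by $O(R^{-4})$. On $s\le3R$, put $\phi=1+R^{-3}s^2$ and $\hat g=\phi^{-2}g'$. Then
$$\operatorname{Ric}_{\hat g}=\operatorname{Ric}_{g'}+2\phi^{-1}\operatorname{Hess}\phi+\big(\phi^{-1}\Delta\phi-3\phi^{-2}|\nabla\phi|^2\big)g'.$$
The Ricci eigenvalues of $\hat g$ are therefore
$$R^{-3}\big(12\pm4s^{-4}+O(R^{-1})\big),$$
each sign occurring twice. The smallest is at least $\frac16-o(1)$ times their sum, so (20) holds for large $R$.

On $2R\le s\le3R$, the metric $\hat g$ has constant curvature $4R^{-3}$. After scaling to curvature $1$, this region is an annulus of radii $O(R^{-1/2})$ about a pole of $S^4$, divided by $\pm1\in SU(2)$. For large $R$, we can thus insert the quotient of $\hat g$ by $G_d/\{\pm1\}$ in place of a small ball about the singular point. The two metrics agree on an annulus.

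In the charts (11) with $N=2$, the group $G_d$ acts with weights $(\zeta^{\pm2},\zeta^{\mp2})$. So the inserted region is smooth except for two points with group $G_{d/2}$.

Finitely many such steps resolve each $p'_j$. The cylinders separating these points are untouched. The result is a smooth, complete, noncompact four-manifold satisfying (20). ∎

This last resolution does not preserve the two-sided curvature bound, and Theorem B is not claimed in dimension four.
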